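\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fp}{\mathfrak p}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{im}

\begin{document}

\title{The Maximal Symmetry Rank of Non-negatively Curved Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a torus acting effectively by isometries on a closed simply connected $n$-manifold of non-negative sectional curvature has dimension at most $2n/3$. This is the sharp bound predicted by the maximal symmetry rank conjecture. We also show that if the dimension of the torus equals $2n/3$, then the manifold is equivariantly diffeomorphic to a product of $3$-spheres.
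\end{abstract}
\maketitle

\centerline{\bf Table of contents}
\vskip .2cm
1. Introduction
\vskip .2cm
2. Locally parallel Killing fields
\vskip .2cm
3. Proofs of the main theorems

\section{\bf Introduction}

The symmetry rank of a closed Riemannian manifold is the largest dimension of a torus acting on it effectively by isometries. Grove and Searle \cite{GrS} showed that in dimension $n$ and positive sectional curvature it is at most $\lfloor (n+1)/2\rfloor$, and they classified the manifolds attaining this value. In non-negative curvature, products of $3$-spheres are simply connected examples of symmetry rank $2n/3$. The maximal symmetry rank conjecture asserts that no simply connected example does better. We prove this bound in all dimensions.

Throughout, {\it $M$ is a closed connected smooth Riemannian $n$-manifold of non-negative sectional curvature, and $T$ is a $k$-dimensional torus acting on it effectively by isometries}. We identify the Lie algebra $\ft$ of $T$ with a space of commuting Killing fields. We write $\fp\subset\ft$ for the subspace of fields that are parallel on all of $M$, and put $m=n-k$.

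\begin{definition}
The action is {\it isotropy-maximal} if some isotropy group has dimension $m$, which is the largest possible value.
\end{definition}

The conjecture was stated by Galaz-Garc\'{\i}a and Searle \cite{GS} and sharpened by Escher and Searle \cite{ES}. It concerns simply connected $M$ and has two parts. The {\it rank bound} says that $k\le\lfloor 2n/3\rfloor$. The {\it classification} says that if $k=\lfloor 2n/3\rfloor$, then $M$ is equivariantly diffeomorphic to the quotient of a product of spheres of dimension at least $3$ by a free linear torus action. Our main result is the following.

\begin{theorem}\label{main}
Let $M$ and $T$ be as above.
\begin{enumerate}[\rm(i)]
\item One has $\dim\fp\ge 3k-2n$. In particular, $3k\le 2n+b_1(M)$.
\item If $M$ is simply connected and $3k=2n$, then the action is isotropy-maximal.
\end{enumerate}
\end{theorem}

To our knowledge, the rank bound was previously known for $n\le 12$ and for actions with an isotropy group of dimension at least $m-1$: see \cite{GS}, \cite{ES} and \cite{DES}. Galaz-Garc\'{\i}a, Kerin and Radeschi \cite{GKR} proved it for rationally elliptic manifolds, so that it would also follow from the Bott conjecture. Escher and Searle \cite{ES} classified the isotropy-maximal actions, extending Wiemeler's work \cite{Wie} on torus manifolds. Their classification is used in the second part of the next statement.

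\begin{corollary}\label{cor}
Assume that $M$ is simply connected.
\begin{enumerate}[\rm(i)]
\item One has $k\le\lfloor 2n/3\rfloor$, and this bound is attained for every $n\ge2$.
\item If $3k=2n$, then $M$ is equivariantly diffeomorphic to $(S^3)^{n/3}$ with a linear action.
\end{enumerate}
\end{corollary}

Thus the whole conjecture holds when $3$ divides $n$. For other $n$ we prove the rank bound, but not the classification.

As an application, let $B$ be a closed simply connected manifold with $b_2(B)>2\dim B$. Let $E\to B$ be the principal torus bundle whose Euler classes form a basis of $H^2(B;\mathbb Z)$. Then $E$ is simply connected, so it carries no invariant metric of non-negative sectional curvature.

\begin{remark}
Ricci curvature does not suffice for the rank bound. Corro and Galaz-Garc\'{\i}a \cite{CoG} construct simply connected $n$-manifolds of positive Ricci curvature with an isometric action of a torus of dimension $n-4$.
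\end{remark}

The proof is organized as follows. The orbits of $T$ are flat, so the Gauss equation restricts their second fundamental forms. In positive curvature this observation is due to Wilking, and it was developed by Mouill\'e \cite{Mou}. We combine it with Florit's bound \cite{Fl} on the nullity of a submanifold of non-positive extrinsic curvature. When $k>2m$, this leads to Killing fields that are parallel near a generic point.

For a smooth metric such fields need not be parallel everywhere. In Section 2 we show that the regions on which they are parallel are convex, and that exactly one parallel field is lost at a nearest boundary point. In Section 3 we adjoin the directions of these boundary points to the second fundamental form and apply Florit's bound to the enlarged form.

\section{\bf Locally parallel Killing fields}

We first study the covariant derivatives of the fields in $\ft$ at a generic point. We then compare the fields that are parallel near that point with those that are parallel on $M$.

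\subsection{Basic properties of commuting Killing fields}

Our conventions are $R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$ and $K(X,Y)=\la R(X,Y)Y,X\ra\ge0$. Since the Jacobi operators are positive semi-definite,
\begin{equation}\label{flat}
K(X,Y)=0\quad\Longrightarrow\quad R(X,Y)Y=0=R(Y,X)X.
\end{equation}

\begin{definition}
For $v,w\in\ft$, let $D_v$ be the skew-symmetric endomorphism $X\mapsto\nabla_Xv$, and put $\alpha(v,w)=D_vw$. For $x\in M$, put
\[
\Delta_x=\{v\in\ft\mid \alpha_x(v,w)=0\text{ for all }w\in\ft\},\qquad
Z_x=\{v\in\ft\mid D_v=0\text{ at }x\}.
\]
Thus $\fp\subset Z_x\subset\Delta_x$. Let $M_0$ be the open dense set of points with finite isotropy. For $x\in M_0$, let $H_x$ be the normal space of the orbit, which has dimension $m$. Let $\Omega\subset M_0$ be the set of points near which $\dim\Delta_x$ and $\dim Z_x$ are constant. It is open and dense by semi-continuity.
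\end{definition}

Since the fields commute, $\alpha$ is symmetric. For $u,v,w\in\ft$, the expression $\la D_vw,u\ra$ is symmetric in $(v,w)$ and skew in $(w,u)$, so it vanishes. Hence $\alpha$ takes values normal to the orbits.

A Killing field satisfies $\nabla_XD_v=R(X,v)$. Differentiating $D_vw=D_wv$ and using the first Bianchi identity, we obtain, at every point of $M$,
\begin{equation}\label{gauss}
R(v,w)=[D_v,D_w],\qquad K(v,w)=|\alpha(v,w)|^2-\la\alpha(v,v),\alpha(w,w)\ra.
\end{equation}
In particular, $R(v,w)w=D_v\alpha(w,w)-D_w\alpha(v,w)$. Together with \eqref{flat}, this gives
\begin{equation}\label{kill}
\alpha(v,w)=0\ \text{ and }\ \alpha(v,v)\perp\alpha(w,w)\quad\Longrightarrow\quad D_v\alpha(w,w)=0.
\end{equation}

\begin{proposition}\label{generic}
Let $x\in\Omega$.
\begin{enumerate}[\rm(i)]
\item Every $v\in Z_x$ is parallel on a neighborhood of $x$.
\item Let $E\subset T_xM$ be a subspace such that $D_v(E^\perp)=0$ for all $v\in\Delta_x$. Then
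\[\dim\Delta_x-\dim Z_x\le\dim E.\]
\end{enumerate}
\end{proposition}

\begin{proof}
Near $x$, the spaces $\Delta_q$ and $Z_q$ form smooth subbundles of the trivial bundle with fiber $\ft$. Let $v,w\in\Delta_x$, and extend $v$ to a local section $\tilde v$ of $\Delta$. Differentiating the identity $\alpha_q(\tilde v(q),w)=0$ in a direction $X\in T_xM$ gives
\[
\alpha(d\tilde v(X),w)+R(X,v)w+D_vD_wX=0.
\]
The first term vanishes because $w\in\Delta_x$. Therefore
\begin{equation}\label{null}
R(v,X)w=D_vD_wX,\qquad K(X,v)=|D_vX|^2\qquad(v,w\in\Delta_x).
\end{equation}

(i) Let $v\in Z_x$. By \eqref{null} and \eqref{flat}, $R(v,X)X=0$ for all $X$. So $\la R(v,X)Y,Y'\ra$ is alternating in $X,Y,Y'$, and the Bianchi identity forces it to vanish. Now take $\tilde v$ to be a local section of $Z$ through $v$. Differentiating $D_{\tilde v}=0$ gives
\[D_{d\tilde v(X)}=-R(X,v)=0,\]
that is, $d\tilde v(X)\in Z_x$. This holds at every point of $\Omega$. Hence the subspace $Z_q\subset\ft$ is locally constant on $\Omega$, which proves (i).

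(ii) Let $v,w\in\Delta_x$. We claim that $D_w$ preserves $\ker D_v$. By \eqref{null} and \eqref{flat}, $R(v,Y)Y=0$ for all $Y\in\ker D_v$. The vector $w(x)$ belongs to this kernel. So for $X\in\ker D_v$, polarization together with \eqref{gauss} and \eqref{null} gives
\[
0=R(v,X)w+R(v,w)X=D_vD_wX+[D_v,D_w]X=2D_vD_wX.
\]
This proves the claim.

The operators $D_v$, $v\in\Delta_x$, are skew and preserve $E$. Decompose $E$ into an orthogonal sum of minimal non-zero invariant subspaces $E_j$. Choose $0\ne X_j\in E_j$ and put $X=\sum X_j$. If $D_vX=0$, then each $E_j\cap\ker D_v$ is non-zero, and it is invariant by the claim. It therefore equals $E_j$, and $D_v=0$. Thus $v\mapsto D_vX$ embeds $\Delta_x/Z_x$ in $E$.
\end{proof}

\subsection{Convexity of the parallel regions}

The rest of this section is devoted to the following theorem. It supplies one horizontal unit vector for each dimension of $Z_x/\fp$.

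\begin{theorem}\label{directions}
There is a dense subset $\Omega'\subset\Omega$ with the following property. For $x\in\Omega'$ and $s=\dim Z_x-\dim\fp$, there are unit vectors $\eta_1,\dots,\eta_s\in H_x$ such that:
\begin{enumerate}[\rm(i)]
\item $\la\eta_i,\eta_j\ra\le0$ for $i\ne j$;
\item $\la\eta_i,\alpha(w,w)\ra\le0$ for all $i$ and all $w\in\ft$, and equality implies $D_w\eta_i=0$.
\end{enumerate}
\end{theorem}

Let $C>0$ be an upper bound for the sectional curvature. Fix $\rho>0$, smaller than the convexity radius, with $C\rho^2<2$. We need the following form of the second Rauch comparison theorem.

\begin{lemma}\label{rauch}
Let $J$ be a Jacobi field along a unit speed geodesic $\gamma$, with $J'(0)=0$. For $0<t\le\rho$ one has $\la J,J'\ra(t)\le0$, with equality only if $J'=0$ on $[0,t]$.
\end{lemma}

\begin{proof}
Put $\kappa=K(J,\gamma')$. The Jacobi operator has eigenvalues in $[0,C]$, so $|J''|^2\le C\kappa$. By the Cauchy--Schwarz inequality, $|J'(\tau)|^2\le C\tau\int_0^t\kappa$ for $\tau\le t$. Hence
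\[
\la J,J'\ra(t)=\int_0^t\bigl(|J'|^2-\kappa\bigr)\le\Bigl(\frac{Ct^2}{2}-1\Bigr)\int_0^t\kappa\le0.
\]
Equality forces $\kappa=0$, and then $J'=0$, on $[0,t]$.
\end{proof}

\begin{definition}
For a subspace $L\subset\ft$, let $U_L$ be the open set of points near which all fields of $L$ are parallel. A {\it parallel region} for $L$ is the closure $P$ of a connected component $U$ of $U_L$.
\end{definition}

Such a region is $T$-invariant, since $T$ is connected and preserves each field of $\ft$. Each $v\in L$ has constant length on $P$, which we denote by $c_v$.

\begin{lemma}\label{convex}
Let $P=\overline U$ be a parallel region for $L$.
\begin{enumerate}[\rm(i)]
\item Let $q\in U$ and $0<\dist(q,q')<\rho$. Suppose that $|v(q')|=c_v$ for all $v\in L$. Then $L\subset Z_{q'}$, and the half-open segment $[q,q')$ lies in $U$.
\item The interior of $P$ is $U$, and $P$ contains the segment joining any two of its points at distance less than $\rho$.
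\end{enumerate}
\end{lemma}

\begin{proof}
(i) Take an open ball $B\subset U$ around $q$ that is contained in $B(q',\rho)\setminus\{q'\}$. For $y\in B$, each $v\in L$ is a Jacobi field along $[y,q']$ with zero initial derivative and the same length at both ends. By Lemma \ref{rauch}, it is parallel along this segment. The terminal velocities of these segments span $T_{q'}M$, so $L\subset Z_{q'}$.

The union $N$ of the segments $[y,q')$, $y\in B$, is open, and $|v|=c_v$ on $N$. By the assertion just proved, all $v\in L$ are parallel on $N\cap B(q,\rho)$. This is a neighborhood of $[q,q')$. So the segment lies in $U_L$, and hence in $U$.

(ii) The assertion on segments follows from (i) by approximating one endpoint by points of $U$. If $q'$ is an interior point of $P$, choose $q\in U$ close to it. By (i), the fields of $L$ are parallel near $q'$. Thus $q'\in U_L\cap\overline U=U$.
\end{proof}

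If $P\ne M$, then $P$ is a compact, connected, locally convex set with non-empty boundary $P\setminus U$. In non-negative curvature, the distance to the boundary of such a set is concave along geodesics in the set, by Cheeger and Gromoll \cite[Theorem 1.10]{CG}. Thus
\[
f_P=\dist(\,\cdot\,,\partial P)
\]
is a concave, $T$-invariant, $1$-Lipschitz function on $P$.

\begin{lemma}\label{wall}
Let $P=\overline U\ne M$ be a parallel region for $L$, and let $x\in U$. Let $\gamma:[0,r]\to M$ be a shortest unit speed geodesic from $x$ to $\partial P$, and put $p=\gamma(r)$.
\begin{enumerate}[\rm(i)]
\item The subspace $L'\subset L$ of fields that are parallel near $p$ has codimension one.
\item Let $Q\ne M$ be a parallel region, for any subspace of $\ft$, whose interior contains $\gamma([0,r])$. Then $f_Q\circ\gamma$ is non-decreasing on $[0,r]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $p\notin U_L$, we have $L'\ne L$. Extend $\gamma$ beyond $p$, and put $\nu=\gamma'(r)$ and $q_t=\gamma(r+t)$. For $e\in T_pM$, let $e_t$ be its parallel translate to $q_t$. We first show that, for each unit vector $e$ with $\la e,\nu\ra>0$ and all sufficiently small $t>0$,
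\begin{equation}\label{outward}
\la\alpha_{q_t}(v,v),e_t\ra>0\qquad\text{for all }v\in L\setminus L'.
\end{equation}

Let $v\in L\setminus L'$ and $0<t<\rho/2$. Then $|v(q_t)|\ne c_v$. Otherwise Lemma \ref{convex}(i), applied to the line $\R v$, a point of $\gamma$ just before $p$, and $q'=q_t$, would show that $v$ is parallel near $p$.

By the first variation formula, there is $0<\varepsilon<\rho$ with $\exp_p(-\varepsilon e)\in B(x,r)\subset U$. So $y_t=\exp_{q_t}(-\varepsilon e_t)$ lies in $U$ for small $t$, independently of $v$. Along the segment from $y_t$ to $q_t$, the field $v$ has zero initial derivative and non-constant length. Lemma \ref{rauch} gives $\la v,D_ve_t\ra<0$ at $q_t$. This is \eqref{outward}, because $D_v$ is skew.

(i) Suppose that $v,w\in L$ are linearly independent modulo $L'$. Choose an orthonormal basis $e^1,\dots,e^n$ of $T_pM$ with $\la e^a,\nu\ra=1/\sqrt n$ for all $a$. By \eqref{outward}, for small $t$ all the forms $\alpha^a=\la\alpha_{q_t},e^a_t\ra$ are positive definite on the span of $v$ and $w$. Then \eqref{gauss} gives, at $q_t$,
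\[
K(v,w)=-\sum_a\bigl(\alpha^a(v,v)\alpha^a(w,w)-\alpha^a(v,w)^2\bigr)<0,
\]
a contradiction.

(ii) Put $f=f_Q$ and fix $v\in L\setminus L'$. Let $\xi_t$ be the unit vector in the direction of $\alpha_{q_t}(v,v)$. By \eqref{outward}, any limit of $\xi_t$ as $t\to0^+$ has non-negative inner product with every $e$ such that $\la e,\nu\ra>0$. Hence $\xi_t\to\nu$.

Let $\phi_\tau$ be the flow of $v$, and let $q$ be an interior point of $Q$. In normal coordinates at $q$,
\[
\phi_{\pm\tau}(q)=\pm\tau v(q)+\tfrac12\tau^2\alpha_q(v,v)+O(\tau^3).
\]
The geodesic midpoint of these two points is $\frac12\tau^2\alpha_q(v,v)+O(\tau^3)$. By invariance and concavity, the value of $f$ there is at least $f(q)$. Since $f$ is Lipschitz, its one-sided derivative at $q$ in the direction $\alpha_q(v,v)$ is non-negative.

Apply this at $q=q_t$. As $f$ is $1$-Lipschitz, the right derivative of $f\circ\gamma$ at $r+t$ is at least $-|\gamma'(r+t)-\xi_t|$, which tends to $0$. By concavity, the right derivative of $f\circ\gamma$ is non-negative on $[0,r]$.
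\end{proof}

\begin{proof}[Proof of Theorem \ref{directions}]
Fix a countable basis of open sets $B$ of $M$, and let $Z(B)\subset\ft$ consist of the fields that are parallel on $B$. For every point, the space of fields that are parallel near it equals some $Z(B)$, because $\ft$ has finite dimension. Let $\mathcal L$ be the countable family of finite intersections of the spaces $Z(B)$. Its members have countably many parallel regions in total.

By Alexandrov's theorem, a concave function on a Riemannian manifold has a second order Taylor expansion at almost every point: see \cite{Ba}. Remove from $\Omega$ the exceptional null sets of the functions $f_P$ on the interiors of all these regions $P\ne M$. The remaining set $\Omega'$ is dense.

Let $x\in\Omega'$, and put $L_0=Z_x$. By Proposition \ref{generic}(i), $L_0$ is the space of fields that are parallel near $x$, so $L_0\in\mathcal L$. Suppose that $L_{i-1}\in\mathcal L$ has been defined, with $\fp\subsetneq L_{i-1}\subset L_0$. Let $P_i$ be the parallel region for $L_{i-1}$ whose interior contains $x$. Then $P_i\ne M$. Choose a shortest unit speed geodesic $\gamma_i$ from $x$ to $\partial P_i$, and put $\eta_i=\gamma_i'(0)$. Let $L_i\subset L_{i-1}$ consist of the fields that are parallel near the endpoint of $\gamma_i$.

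The space $L_i$ belongs to $\mathcal L$ and contains $\fp$. By Lemma \ref{wall}(i), it has codimension one in $L_{i-1}$. So the construction stops after exactly $s$ steps.

The function $f_i=f_{P_i}$ is differentiable at $x$, is $1$-Lipschitz, and decreases at unit rate along $\gamma_i$. Its gradient at $x$ is therefore $-\eta_i$, and invariance gives $\eta_i\in H_x$.

Let $i<j$. The fields of $L_{j-1}\subset L_i$ are parallel near every point of $\gamma_i$, including its endpoint. So $\gamma_i$ lies in the interior of $P_j$. By Lemma \ref{wall}(ii), $-\la\eta_j,\eta_i\ra=(f_j\circ\gamma_i)'(0)\ge0$. This proves (i).

For (ii), write $f=f_i$ and $\eta=\eta_i$. In normal coordinates at $x$,
\[
f(\xi)=f(0)-\la\eta,\xi\ra-\tfrac12\la S\xi,\xi\ra+o(|\xi|^2),
\]
where $S$ is symmetric and positive semi-definite. The flow of $w\in\ft$ satisfies
\[
\phi_\tau(\tau\xi)=\tau(\xi+w)+\tau^2\bigl(D_w\xi+\tfrac12\alpha(w,w)\bigr)+O(\tau^3).
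\]
Comparing the terms of order $\tau^2$ in $f(\phi_\tau(\tau\xi))=f(\tau\xi)$, we find
\[
\la\eta,D_w\xi\ra+\la Sw,\xi\ra+\tfrac12\la\eta,\alpha(w,w)\ra+\tfrac12\la Sw,w\ra=0
\]
for all $\xi$. Hence $D_w\eta=Sw$ and $\la\eta,\alpha(w,w)\ra=-\la Sw,w\ra\le0$. Equality implies $Sw=0$, since $S$ is semi-definite.
\end{proof}

\section{\bf Proofs of the main theorems}

We start with a known algebraic result. The inequality is due to Florit \cite{Fl}, and the case of equality to Florit and Zheng \cite{FZ}. We include a proof, since our form will not be given as a second fundamental form.

\begin{proposition}\label{florit}
Let $V$ be a finite-dimensional real vector space and $W$ a Euclidean space of dimension $\ell$. Let $\beta:V\times V\to W$ be a symmetric bilinear map such that
\begin{equation}\label{nonpos}
\la\beta(y,y),\beta(z,z)\ra\le|\beta(y,z)|^2\qquad(y,z\in V).
\end{equation}
Assume that $\beta$ is non-degenerate, that is, $\beta(y,\cdot)\ne0$ for $y\ne0$.
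\begin{enumerate}[\rm(i)]
\item One has $\dim V\le2\ell$.
\item If equality holds, there are an orthonormal basis $e_1,\dots,e_\ell$ of $W$ and a decomposition of $V$ into planes $V_1,\dots,V_\ell$ such that $\beta(V_i,V_j)=0$ for $i\ne j$ and $\beta(V_i,V_i)=\R e_i$. In particular, if $\beta(y,\cdot)$ has rank one, then $y$ lies in one of the $V_i$.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that $\beta(t,t)=0$. Apply \eqref{nonpos} to $t+\varepsilon z$ and $y\in\ker\beta(t,\cdot)$. The term of first order in $\varepsilon$ must vanish. After polarization, this says that
\begin{equation}\label{orth}
\beta(y,y')\perp\im\beta(t,\cdot)\qquad\text{for }y,y'\in\ker\beta(t,\cdot).
\end{equation}

(i) We first find a subspace $A\subset V$ with $\beta(A,A)=0$ and $\dim A\ge\dim V-\ell$. This step does not use non-degeneracy, and we argue by induction on $\dim V$. We may assume that $\dim V>\ell$. Then the $\ell$ complex quadratic equations $\beta(\zeta,\zeta)=0$ have a non-zero solution $\zeta=y+\sqrt{-1}\,z$. Thus $\beta(y,y)=\beta(z,z)$ and $\beta(y,z)=0$, and \eqref{nonpos} gives $\beta(y,y)=\beta(z,z)=0$. So there is $t\ne0$ with $\beta(t,t)=0$. (This is Otsuki's lemma.)

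Let $r$ be the rank of $\beta(t,\cdot)$. By \eqref{orth}, $\beta$ induces a form on $\ker\beta(t,\cdot)/\R t$, a space of dimension $\dim V-r-1$, with values in a space of dimension $\ell-r$. We take for $A$ the preimage of the subspace given by induction.

For $y\in V$, let $b_y:A\to W$ be the map $\beta(\cdot,y)$. Choose $u\in V$ such that $b_u$ has maximal rank, and let $t\in\ker b_u$. Then $b_yt\in\im b_u$ for every $y$, since otherwise $b_u+\varepsilon b_y$ would have larger rank for small $\varepsilon\ne0$. On the other hand, $A$ and $u$ lie in $\ker\beta(t,\cdot)$, so \eqref{orth} gives $b_yt\perp\im b_u$. Hence $\beta(t,\cdot)=0$ and $t=0$. Thus $b_u$ is injective, and $\dim V-\ell\le\dim A\le\ell$.

(ii) Now $b_u$ is an isomorphism. Put $B_y=b_yb_u^{-1}$. For $t,t'\in A$, the terms of order $\varepsilon^2$ in \eqref{nonpos}, applied to $t+\varepsilon u$ and $t'+\varepsilon y$, give
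\[
4\la b_ut,b_yt'\ra\le|b_yt+b_ut'|^2.
\]
Choosing $b_ut=\xi$ and $b_ut'=-B_y\xi$, we obtain $\la\xi,B_y^2\xi\ra\ge0$. Replacing $y$ by $y-au$ shows that $\la\xi,(B_y-a)^2\xi\ra\ge0$ for all $a\in\R$ and $\xi\in W$. So all eigenvalues of $B_y$ are real.

If $\xi=b_ut$ lies in $\ker(B_y-a)$, then $y-au\in\ker\beta(t,\cdot)$. By \eqref{orth},
\[
B_z\xi\perp\im(B_y-a)\qquad\text{for all }z\in V.
\]
Taking $z=u$ gives $\ker(B_y-a)=\im(B_y-a)^\perp$. It follows that $B_y$ is diagonalizable with orthogonal eigenspaces, and that every $B_z$ preserves these eigenspaces. Hence the operators $B_y$ have a common orthonormal eigenbasis $e_1,\dots,e_\ell$.

With $t_i=b_u^{-1}e_i$, we have $\beta(t_i,y)=\mu_i(y)e_i$ for a non-zero linear form $\mu_i$. By \eqref{orth}, the scalar form $\beta_i=\la\beta,e_i\ra$ vanishes on the hyperplane $\ker\mu_i$. So its radical has codimension at most two. The $\ell$ radicals have zero intersection and $\dim V=2\ell$. Therefore $V\to\bigoplus_iV/\operatorname{rad}\beta_i$ is an isomorphism and each summand is a plane. This gives the decomposition. Finally, the rank of $\beta(y,\cdot)$ is the number of non-zero components of $y$.
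\end{proof}

We now combine this with the results of Section 2.

\begin{theorem}\label{count}
One has $k-\dim\fp\le2m$. If equality holds, then the distribution $H$ on $M_0$ is integrable.
\end{theorem}

\begin{proof}
Fix $x\in\Omega'$, and take $\eta_1,\dots,\eta_s$ as in Theorem \ref{directions}. Let $W\subset H_x$ be spanned by these vectors and the values of $\alpha_x$, and put $\ell=\dim W$. On $V=(\ft/\Delta_x)\oplus\R^s$, define
\[
\beta\bigl((v,a),(w,b)\bigr)=\alpha(v,w)+\sum_ia_ib_i\,\eta_i.
\]
This form is non-degenerate. For $y=(v,a)$ and $z=(w,b)$, expansion and \eqref{gauss} give
\begin{equation}\label{expand}
\begin{split}
\la\beta(y,y),\beta(z,z)\ra-|\beta(y,z)|^2={}&-K(v,w)+\sum_i\la\eta_i,\alpha(b_iv-a_iw,\,b_iv-a_iw)\ra\\
&+\sum_{i<j}(a_ib_j-a_jb_i)^2\la\eta_i,\eta_j\ra.
\end{split}
\end{equation}
Every term on the right is non-positive, by the curvature assumption and Theorem \ref{directions}. So Proposition \ref{florit}(i) gives
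\begin{equation}\label{first}
k-\dim\Delta_x+s\le2\ell.
\end{equation}

Let $v\in\Delta_x$. Then $D_v$ annihilates the tangent space of the orbit, by definition. It annihilates the values of $\alpha$ by \eqref{kill}, and the vectors $\eta_i$ by Theorem \ref{directions}(ii). Proposition \ref{generic}(ii), with $E=H_x\cap W^\perp$, therefore gives
\begin{equation}\label{second}
\dim\Delta_x-\dim Z_x\le m-\ell.
\end{equation}
Adding \eqref{first} and \eqref{second}, and using $s=\dim Z_x-\dim\fp$, we obtain
\[
k-\dim\fp\le m+\ell\le2m.
\]

Suppose that equality holds. Then $W=H_x$, $\Delta_x=Z_x$ and $\dim V=2m$. Take $V_i$ and $e_i$ as in Proposition \ref{florit}(ii). For each standard basis vector $\epsilon_a$ of $\R^s$, the map $\beta(\epsilon_a,\cdot)$ has rank one. So $\epsilon_a$ lies in some $V_j$, and then $\eta_a=\pm e_j$. The space $\ft/\Delta_x$ is the common kernel of these maps. It is therefore the direct sum of its intersections with the $V_i$.

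Let $v\in\ft$ have its class in $V_i$, and let $j\ne i$. We claim that $D_ve_j=0$. If $V_j$ contains some $\epsilon_a$, this follows from Theorem \ref{directions}(ii), because $\alpha(v,v)\perp e_j$. Otherwise $V_j\subset\ft/\Delta_x$. We can then choose $w$ with class in $V_j$ and $\alpha(w,w)\ne0$, and the claim follows from \eqref{kill}.

Since $D_v$ is skew, the claim shows that $\la D_vX,Y\ra=0$ for all $X,Y\in H_x$. By linearity this holds for all $v\in\ft$, and by continuity it holds on all of $M_0$. For sections $X,Y$ of $H$ we get $\la[X,Y],v\ra=-2\la D_vX,Y\ra=0$. Thus $H$ is integrable.
\end{proof}

\noindent{\bf Proof of Theorem \ref{main}.}
Theorem \ref{count} gives $\dim\fp\ge k-2m=3k-2n$. Parallel vector fields are dual to harmonic $1$-forms, so $\dim\fp\le b_1(M)$. This proves (i).

For (ii), we have $\fp=0$ and $k=2m$, so $H$ is integrable. The set $M\setminus M_0$ is a finite union of components of zero sets of non-zero fields in $\ft$. These are closed, invariant, totally geodesic submanifolds of even codimension. If such a component $F$ has codimension two, the fields of $\ft$ that vanish on it form a line $\R v_F$, which is the Lie algebra of a circle.

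We first show that the $v_F$ span $\ft$. Let $\lambda\in\ft^*$ vanish on all of them. Define a $1$-form $\theta$ on $M_0$ by $\theta|_H=0$ and $\theta(v)=\lambda(v)$ for $v\in\ft$. It is closed, because it is invariant and $H$ is integrable. By general position, $\pi_1(M_0)$ is normally generated by the meridians of the components $F$ of codimension two. These meridians can be taken to be orbits of $v_F$, so $\theta$ is exact. Integrating over the orbits of circle subgroups of $T$ gives $\lambda=0$.

Choose components $F_1,\dots,F_{2m}$ of codimension two whose fields $v_1,\dots,v_{2m}$ form a basis of $\ft$. It suffices to show that $m$ of them have a common point. The argument for this is a standard one for orbit spaces with many faces; compare \cite{Wor}.

Put $d_i=\dist(\,\cdot\,,F_i)$, and let $M_1$ be the set of points with trivial isotropy. Its complement is a finite union of submanifolds of codimension at least two, so $M_1$ is connected and has full measure. A shortest geodesic from a point of $M_1$ to $F_i$ is horizontal, and it stays in $M_1$ before its endpoint. Indeed, an element of $T$ fixing an interior point fixes the unique shortest geodesic from that point to $F_i$, and hence the whole geodesic.

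The set $F_i/T$ is a face of the boundary of $M/T$. In a non-negatively curved orbit space, the distance to a boundary face is concave: see \cite{Pe} and \cite{Wil}. So $d_i$ is concave along horizontal geodesics in $M_1$.

Let $\gamma:[0,r]\to M$ be a shortest unit speed geodesic from a point of $M_1$ to $F_i$, and let $j\ne i$. We claim that $d_j\circ\gamma$ is non-decreasing. First, $\gamma(r)\notin F_j$. Otherwise $D_{v_i}$ and $D_{v_j}$ would be commuting, linearly independent, skew operators of rank two at $\gamma(r)$. Then $D_{v_j}$ would annihilate $\im D_{v_i}$, which contains $\gamma'(r)$, and $v_j$ would vanish along $\gamma$. This is impossible.

Thus $d_j$ is semi-concave near $\gamma(r)$. The function $t\mapsto d_j(\gamma(r+t))$ is even, since an element of $T$ fixes $F_i$ and acts as $-1$ on its normal planes. So its left derivative at $0$ is non-negative. Concavity on $[0,r]$ now proves the claim.

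At almost every $x\in M_1$ all the $d_i$ are differentiable. By the claim, their gradients $\zeta_i$ are $2m$ unit vectors in $H_x$ with pairwise non-positive inner products. As in \eqref{expand}, the form $\sum a_ib_i\zeta_i$ on $\R^{2m}$ satisfies \eqref{nonpos}. Proposition \ref{florit}(ii) shows that the $\zeta_i$ are the vectors of an orthonormal basis together with their negatives. Hence the Lipschitz function $\sum d_i$ has zero gradient almost everywhere, and is constant.

Each $d_i$ is therefore affine along horizontal geodesics in $M_1$. By the first variation formula, every point of $M_1$ has a unique shortest geodesic to $F_i$. So the gradients $\zeta_i$ exist and are continuous on $M_1$. For $i\ne j$, the product $\la\zeta_i,\zeta_j\ra$ takes values in $\{0,-1\}$, and is thus constant. After renumbering, $\zeta_1,\dots,\zeta_m$ are orthonormal on $M_1$.

For $i\le m$, moving along the shortest geodesic to $F_i$ makes $d_i$ arbitrarily small and leaves the other $d_j$, $j\le m$, unchanged. Doing this for $i=1,\dots,m$ in turn, we find points at which $d_1,\dots,d_m$ are all arbitrarily small. By compactness, $F_1\cap\dots\cap F_m\ne\emptyset$. The isotropy algebra at a point of this intersection contains $v_1,\dots,v_m$, which proves (ii). \qed

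\vskip .2cm
\noindent{\bf Proof of Corollary \ref{cor}.}
The bound in (i) is Theorem \ref{main}(i) with $b_1(M)=0$. It is attained by the standard actions on $(S^3)^j$, $(S^3)^j\times S^2$ and $(S^3)^j\times S^4$.

In (ii), the action is isotropy-maximal by Theorem \ref{main}(ii). Escher and Searle \cite[Theorem A]{ES} prove that a closed, simply connected, non-negatively curved manifold with such an action is equivariantly diffeomorphic to a quotient $Y/T^l$. Here $Y$ is a product of spheres of dimension at least $3$, the torus $T^l$ acts freely and linearly, and the action on the quotient is induced by a linear action on $Y$.

Thus a torus of dimension $k+l$ acts effectively and linearly on $Y$, and $\dim Y=n+l$. For $d\ge3$, the rank of $\mathrm{SO}(d+1)$ is at most $2d/3$, with equality only for $d=3$. So $3(k+l)\le2(n+l)$. Since $3k=2n$, we conclude that $l=0$ and that every factor of $Y$ is a $3$-sphere. \qed

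\end{document}
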